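# The entropy power inequality in the positive semidefinite order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Covariance and Fisher information are matrices, and their convolution inequalities hold in the positive semidefinite order. We show that entropy power has the same structure. To every random vector $X$ on $\mathbb R^d$ with finite entropy and variance we attach a canonical matrix $\mathbf N(X)\succ0$, whose determinant is the $d$-th power of the entropy power. For independent $X,Y$ we prove
$$\mathbf N(X+Y)\succeq \mathbf N(X)+\mathbf N(Y).$$
Equality holds exactly for Gaussians, with no condition on their covariances. The matrix is monotone under conditioning, and it lifts the logarithmic Sobolev inequality and Courtade's reverse entropy power inequality to matrix inequalities. The single Gaussian $\mathcal N(0,\mathbf N(X))$ can replace $X$ simultaneously in all entropic inequalities of Brascamp–Lieb type, forward and reverse. Applications include matrix monotonicity in the central limit theorem, a frequency-by-frequency entropy power inequality for stationary processes, direct converses for vector Gaussian coding problems, and a refinement of the Brunn–Minkowski inequality.

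## 1 Introduction

Let $X$ be a random vector on $\mathbb R^d$ with density $f$. Its entropy, entropy power and Fisher information matrix are
$$h(X)=-\int f\log f,\qquad N(X)=\frac{e^{2h(X)/d}}{2\pi e},\qquad \mathbf J(X)=\int f\,(\nabla\log f)(\nabla \log f)^{T}.$$
We write $J=\operatorname{tr}\mathbf J$. For independent $X,Y$, the entropy power inequality (EPI) and the Fisher information inequality (FII) [1, 2, 3] read
$$N(X+Y)\ge N(X)+N(Y),\tag{1}$$
$$\mathbf J(X+Y)^{-1}\succeq \mathbf J(X)^{-1}+\mathbf J(Y)^{-1}.\tag{2}$$
Stam's inequality $N(X)J(X)\ge d$ connects the two functionals, and is equivalent to the Gaussian logarithmic Sobolev inequality (LSI) [4]. Courtade [5] tied these relations together through a reverse EPI,
$$N(X+Y)\le N(X)N(Y)\,\frac{J(X)+J(Y)}{d}.\tag{3}$$

Inequality (2) carries information in every direction, and it is an equality for every pair of Gaussians. Inequality (1) compares numbers, and it is strict for Gaussians unless their covariances are proportional. This defect is the reason that scalar arguments based on the EPI often fail for vectors. Channel enhancement [6], perturbation arguments [7, 8, 9] and the doubling method [10] were developed to work around it.

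There are also many Gaussian comparison theorems that are sensitive to direction. They include the Zamir–Feder inequality [11], the Brascamp–Lieb inequality [12, 13], their unification by Anantharam, Jog and Nair [14], and the reverse and forward–reverse inequalities [15, 16]. The most general one we know is due to Aras and Courtade [17]. These theorems compare $X$ with a Gaussian that is allowed to depend on the inequality being proved.

We show that there is one Gaussian that serves for all of them, and that its covariance obeys the analogue of (2). Throughout, $G_K$ denotes an $\mathcal N(0,K)$ vector independent of everything else. The covariance in question is the solution $M$ of
$$\int_0^\infty\Big(\mathbf J(X+G_{tM})-\frac{M^{-1}}{1+t}\Big)\,dt=0.\tag{4}$$
Thus $X$ and $G_M$ accumulate the same Fisher information *matrix* along the heat flow driven by $M$ itself.

Multiplying (4) by $M$ and taking the trace gives Stam's normalization $h(G_M)=h(X)$. The new points are that the full matrix equation can be solved, and that its solution obeys a comparison principle.

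Several ingredients come from earlier work. We use the estimation-theoretic view of the EPI due to Verdú and Guo [18]. Our comparison principle is modelled on the order properties of the Karcher mean of positive definite matrices [19, 20]. Matrix-valued entropies in a fixed Euclidean structure appear in [21], and the Fisher information matrix is used to study the LSI in [22]. We know of no earlier matrix with the properties stated below.

### Organization

Section 2 states the three main theorems and proves them. Section 3 gives applications to deficits and the central limit theorem, stationary processes, coding theorems and Minkowski sums. Section 4 records what remains open.

## 2 Main Results

### 2.1 The entropy power matrix

We allow side information $U$, taking values in a standard Borel space. The symbols $h(X|U)$, $\operatorname{Cov}(X|U)$ and $\mathbf J(X|U)$ denote the conditional quantities *averaged* over $U$. We call $(X,U)$ **admissible** if $\mathbb E|X|^2<\infty$ and $h(X|U)>-\infty$. We omit $U$ when it is trivial.

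**Theorem 1.** *Let $(X,U)$ be admissible. Equation (4), with $\mathbf J(X+G_{tM}|U)$ in the integrand, has exactly one solution $M\succ0$. This solution, denoted $\mathbf N(X|U)$, has the following properties.*

*(i) $h(X|U)=\frac12\log\det\big(2\pi e\,\mathbf N(X|U)\big)$.*

*(ii) $\mathbf N(X|U)\preceq\operatorname{Cov}(X|U)$. If $\mathbf J(X|U)$ is finite, then $\mathbf N(X|U)\succeq \mathbf J(X|U)^{-1}$.*

*(iii) $\mathbf N(AX|U)\succeq A\,\mathbf N(X|U)A^T$ for every surjective linear map $A$, with equality if $A$ is invertible.*

*(iv) If $(Y,U)$ is admissible and $X,Y$ are conditionally independent given $U$, then $\mathbf N((X,Y)|U)=\mathbf N(X|U)\oplus\mathbf N(Y|U)$.*

*(v) $\mathbf N(X|U,V)\preceq\mathbf N(X|U)$ whenever $h(X|U,V)>-\infty$.*

*(vi) If $X=(X_1,X_2)$ and $M=\mathbf N(X|U)$, then $\mathbf N(X_1|X_2,U)\preceq M_{11}-M_{12}M_{22}^{-1}M_{21}$.*

In dimension one, $\mathbf N(X)=N(X)$. For a Gaussian vector, $\mathbf N(X)$ is the covariance. For independent coordinates it is $\operatorname{diag}(N(X_1),\dots,N(X_d))$, so it is not a rescaling of $\operatorname{Cov}(X)$ or of $\mathbf J(X)^{-1}$. The lower bound in (ii) is a matrix form of Stam's inequality, and hence of the LSI.

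If $X$ is Gaussian given $U$, with covariance $\Sigma_U$, then (4) becomes $\mathbb E\log(M^{-1/2}\Sigma_UM^{-1/2})=0$. In that case $\mathbf N(X|U)$ is the Karcher mean of $\Sigma_U$.

### 2.2 Forward and Reverse Matrix Entropy Power Inequalities

**Theorem 2.** *Let $X,Y$ be independent and admissible on $\mathbb R^d$. Then*
$$\mathbf N(X+Y)\succeq\mathbf N(X)+\mathbf N(Y),\tag{5}$$
*with equality if and only if $X$ and $Y$ are both Gaussian. If their Fisher informations are finite, then also*
$$\big(\mathbf J(X)+\mathbf J(Y)\big)^{-1}\preceq\mathbf N(X|X+Y)\preceq\big(\mathbf N(X)^{-1}+\mathbf N(Y)^{-1}\big)^{-1}.\tag{6}$$

To compare with the scalar theory, take determinants in (6) and use $h(X|X+Y)=h(X)+h(Y)-h(X+Y)$. This gives
$$\det\big(\mathbf N(X)+\mathbf N(Y)\big)\le N(X+Y)^d\le N(X)^dN(Y)^d\det\big(\mathbf J(X)+\mathbf J(Y)\big).\tag{7}$$
The left inequality implies (1), by Minkowski's determinant inequality. The right one implies (3), by the AM–GM inequality. So the EPI and its reverse are the two ends of the single chain (6), and both ends are equalities for all Gaussian pairs.

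### 2.3 A Universal Gaussian Comparison

**Theorem 3.** *Let $X_1,\dots,X_m$ be admissible random vectors of arbitrary dimensions, and let $Z_i\sim\mathcal N(0,\mathbf N(X_i))$. Write $X=(X_1,\dots,X_m)$ and $Z=(Z_1,\dots,Z_m)$. Then $h(Z_i)=h(X_i)$ for every $i$, and the following hold.*

*(a) If the $X_i$ are independent and the $Z_i$ are independent, then $h(BX)\ge h(BZ)$ for every surjective linear map $B$.*

*(b) For all surjective linear maps $B_1,\dots,B_r$ and weights $c_j>0$,*
$$\sup\sum_jc_j\,h(B_jX)\ \ge\ \max\sum_jc_j\,h(B_jZ).$$
*The supremum is over couplings of the $X_i$, and the maximum is over jointly Gaussian couplings of the $Z_i$.*

Part (a) shows that passing from $X$ to $Z$ cannot decrease any functional $\sum_i a_ih(X_i)-\sum_j c_jh(B_jX)$. This recovers the Gaussian optimality statements of [11, 12, 13, 14] for admissible vectors. Part (b) does the same for [15, 16]. The strengthening is that $Z_i$ depends only on the law of $X_i$. It does not depend on the maps, the weights or the other vectors.

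### 2.4 Proofs

Fix an admissible pair $(X,U)$ and put $\Sigma=\operatorname{Cov}(X|U)$. Admissibility forces $\Sigma\succ0$. For $K\succ0$ let
$$\mathsf E(K)=\operatorname{Cov}(X\,|\,X+G_K,U),\qquad \mathsf J(K)=\mathbf J(X+G_K|U).$$

We use the following standard facts; see, for example, [3, 23, 24]. By data processing, $\mathsf E$ is nondecreasing and $\mathsf J$ is nonincreasing in $K$, and $\mathsf E(K)\preceq\Sigma$. Tweedie's formula for the conditional mean gives
$$\mathsf E(K)=K-K\mathsf J(K)K.\tag{8}$$
De Bruijn's identity, valid under a finite second moment, gives
$$2h(X+G_{TM}|U)-2h(X|U)=\int_0^T\operatorname{tr}\big(M\mathsf J(tM)\big)\,dt.\tag{9}$$
The conditional versions follow by averaging over $U$.

For $M\succ0$ define
$$\mathcal F(M)=\int_0^\infty\Big(\frac{M}{1+t}-M\mathsf J(tM)M\Big)dt=\int_0^\infty\Big(\mathsf E(tM)-\frac{t}{1+t}M\Big)\frac{dt}{t^2}.\tag{10}$$
The two integrands agree by (8). The integral converges absolutely near $0$ by (9), since $\mathsf J\succeq0$. It converges absolutely at infinity because $\mathsf E\preceq\Sigma$. Equation (4) says that $\mathcal F(M)=0$.

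**Lemma 1.** *The map $\mathcal F$ is continuous on positive definite matrices, and satisfies:*

*(a) $\operatorname{tr}\big(M^{-1}\mathcal F(M)\big)=2h(X|U)-\log\det(2\pi eM)$;*

*(b) $\mathcal F(\lambda M)=\lambda\big(\mathcal F(M)-M\log\lambda\big)$ for $\lambda>0$;*

*(c) if $A\preceq B$ and $v^TAv=v^TBv$, then $v^T\mathcal F(A)v\le v^T\mathcal F(B)v$.*

*Proof.* Splitting (10) at $t=1$ gives $\mathcal F(M)=P(M)-MQ(M)M$, where
$$P(M)=\int_1^\infty\mathsf E(tM)\frac{dt}{t^2},\qquad Q(M)=\int_0^1\mathsf J(tM)\,dt.$$
Both $P$ and $Q$ are monotone in $M$. A change of variables shows that $P(\lambda M)$ and $Q(\lambda M)$ are continuous in $\lambda$. If $M'\to M$, then $\lambda^{-1}M\preceq M'\preceq\lambda M$ with $\lambda\to1$. Continuity of $\mathcal F$ follows.

For (a), identity (9) shows that the left side is the limit, as $T\to\infty$, of
$$d\log(1+T)-2h(X+G_{TM}|U)+2h(X|U).$$
The quantity $2h(X+G_{TM}|U)$ lies between $\log\det(2\pi eTM)$ and $\log\det(2\pi e(TM+\Sigma))$, which gives the claim.

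For (b), substitute $s=\lambda t$ in the second form of (10):
$$\mathcal F(\lambda M)=\lambda\mathcal F(M)+\lambda M\int_0^\infty\Big(\frac1{\lambda+s}-\frac1{1+s}\Big)ds.$$
The last integral equals $-\log\lambda$.

For (c), use the second form of (10) again. The terms $\frac t{1+t}v^TAv$ and $\frac t{1+t}v^TBv$ coincide, and $\mathsf E(tA)\preceq\mathsf E(tB)$. ∎

**Lemma 2 (comparison principle).** *If $A,B\succ0$ and $\mathcal F(A)\succeq0\succeq\mathcal F(B)$, then $A\preceq B$.*

*Proof.* Let $\lambda$ be the least number with $A\preceq\lambda B$. Choose $v\neq0$ with $v^TAv=\lambda v^TBv$. By Lemma 1(c) and (b),
$$0\le v^T\mathcal F(A)v\le v^T\mathcal F(\lambda B)v\le-\lambda\log\lambda\;v^TBv.$$
Hence $\lambda\le1$. ∎

*Proof of Theorem 1.* Uniqueness follows from Lemma 2.

For existence, take $c>\|\mathcal F(I)\|_{\rm op}$ and put $a=e^{-c}$, $b=e^{c}$. By Lemma 1(b), $\mathcal F(aI)\succeq0\succeq\mathcal F(bI)$. Let $\tau$ act on symmetric matrices by truncating their eigenvalues to $[a,b]$. By Brouwer's theorem, the continuous map
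$$M\mapsto\tau\big(M+\mathcal F(M)\big)$$
has a fixed point $M$ in the compact convex set $\{aI\preceq M\preceq bI\}$.

Suppose $M+\mathcal F(M)$ has an eigenvector $v$ with eigenvalue larger than $b$. Then $Mv=bv$ and $v^T\mathcal F(M)v>0$. But Lemma 1(c) gives $v^T\mathcal F(M)v\le v^T\mathcal F(bI)v\le0$, a contradiction. An eigenvalue smaller than $a$ is excluded in the same way. The truncation is therefore inactive, and $\mathcal F(M)=0$.

Lemma 2 now gives the rule that we use from here on:
$$\mathcal F(A)\succeq0\ \Longrightarrow\ \mathbf N(X|U)\succeq A,\qquad\quad \mathcal F(B)\preceq0\ \Longrightarrow\ \mathbf N(X|U)\preceq B.\tag{11}$$

(i) This is Lemma 1(a).

(ii) The best linear estimator gives $\mathsf E(t\Sigma)\preceq\frac t{1+t}\Sigma$, so $\mathcal F(\Sigma)\preceq0$. Now let $L=\mathbf J(X|U)$, which is invertible by the Cramér–Rao inequality. The score of $X+G_{tL^{-1}}$ is a conditional expectation of $\frac1{1+t}\rho_X+\frac t{1+t}\rho_G$, where $\rho_X,\rho_G$ are the scores of the two summands. Hence $\mathsf J(tL^{-1})\preceq\frac{L}{1+t}$, and $\mathcal F(L^{-1})\succeq0$. Apply (11) to both.

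(iii) Complete $A$ to an invertible map $(A,A')$. Subadditivity of entropy and $h(A'X|U)<\infty$ show that $(AX,U)$ is admissible. Since $AX+AG_K$ is a function of $X+G_K$,
$$\mathsf E_{AX}(AKA^T)\succeq A\,\mathsf E_X(K)A^T.$$
With $M=\mathbf N(X|U)$, this yields $\mathcal F_{AX}(AMA^T)\succeq A\mathcal F_X(M)A^T=0$. Apply (11). If $A$ is invertible, apply the result to $A^{-1}$ as well.

(iv) We have $\mathsf E_{(X,Y)}(K_1\oplus K_2)=\mathsf E_X(K_1)\oplus\mathsf E_Y(K_2)$. So the direct sum of the two solutions solves (4).

(v) Additional side information decreases $\mathsf E$, and hence $\mathcal F$. Apply (11).

(vi) The chain rule gives $h(X_1|X_2,U)>-\infty$. Replacing $X_1$ by $X_1-M_{12}M_{22}^{-1}X_2$ does not change $\mathbf N(X_1|X_2,U)$. By (iii), it turns $M$ into $M_1\oplus M_{22}$, where $M_1$ is the Schur complement. Observing $X_2$ exactly is at least as informative as observing it in independent noise, so
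$$\mathsf E_{X_1|X_2,U}(tM_1)\preceq\big[\mathsf E_{X|U}\big(t(M_1\oplus M_{22})\big)\big]_{11}.$$
Thus $\mathcal F_{X_1|X_2,U}(M_1)\preceq0$, and (11) finishes the proof. ∎

*Proof of Theorem 2.* Write $M_X=\mathbf N(X)$ and $M_Y=\mathbf N(Y)$. Inequality (5) follows from (iv), and from (iii) with $A=[I\ \ I]$. Gaussians give equality.

Conversely, suppose equality holds. Then
$$\int_0^\infty\Big(\mathsf E_{X+Y}\big(t(M_X+M_Y)\big)-\mathsf E_X(tM_X)-\mathsf E_Y(tM_Y)\Big)\frac{dt}{t^2}=0.$$
The integrand is positive semidefinite, so it vanishes for some $t$. For this $t$ put $X'=X+G_{tM_X}$ and $Y'=Y+G_{tM_Y}$, with independent noises. Then
$$\mathbb E[X|X']+\mathbb E[Y|Y']=\mathbb E[X+Y|X'+Y'].$$
These regression functions are smooth, and $(X',Y')$ has full support. They therefore satisfy $m_1(x)+m_2(y)=m(x+y)$ everywhere, so they are affine. By Tweedie's formula, $X'$ and $Y'$ have affine scores and are Gaussian. Dividing characteristic functions shows that $X$ and $Y$ are Gaussian.

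It remains to prove (6). By (iii) and (iv),
$$\mathbf N\big((X,X+Y)\big)=\begin{pmatrix}M_X&M_X\\M_X&M_X+M_Y\end{pmatrix}.$$
Its Schur complement is $(M_X^{-1}+M_Y^{-1})^{-1}$, so (vi) gives the upper bound. The conditional score of $X$ given $X+Y$ is $\rho_X(X)-\rho_Y(Y)$, a difference of independent centered vectors. Hence $\mathbf J(X|X+Y)=\mathbf J(X)+\mathbf J(Y)$, and (ii) gives the lower bound. ∎

Theorem 3(b) needs one more tool. The idea of coupling through correlated Brownian motions is taken from Lehec [25] and Courtade–Liu [16].

**Lemma 3.** *Let $R_s=R_0+W_s+\int_0^sv_u\,du$ for $0\le s\le T$. Here $W$ is a standard Brownian motion for a filtration to which $R$ and $v$ are adapted. If $R_0$ is admissible and $\mathcal E=\mathbb E\int_0^T|v_u|^2du<\infty$, then $h(R_T)\ge h(R_0)-\mathcal E/2$.*

*Proof.* Given $R_0$, the law of the path has relative entropy at most $\mathcal E/2$ on average with respect to Brownian motion started at $R_0$ [25, Proposition 1]. The chain rule and data processing then give
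$$D\big(R_T\,\|\,G_{(\sigma+T)I}\big)\le D\big(R_0\,\|\,G_{\sigma I}\big)+\mathcal E/2.$$
Expand both relative entropies and let $\sigma\to\infty$. ∎

*Proof of Theorem 3.* The equality of entropies is (i). Part (a) follows from (iv), (iii) and (i).

For (b), use (iii) to change coordinates so that $\mathbf N(X_i)=I$ for every $i$. Let $k_j$ be the rank of $B_j$. Let $K$ maximize $\sum_jc_j\log\det(B_jKB_j^T)$ over the compact convex set
$$\mathcal K=\{K\succeq0:\ K_{ii}=I\ \text{ for all } i\}.$$
Since $I\in\mathcal K$, the matrices $C_j=B_jKB_j^T$ are invertible.

Put $Q=\sum_jc_jB_j^TC_j^{-1}B_j$. By first-order optimality, $K$ also maximizes $\operatorname{tr}(QK')$ over $K'\in\mathcal K$. This semidefinite program is strictly feasible. By duality there are symmetric matrices $P_i$ with
$$Q\preceq P_1\oplus\dots\oplus P_m,\qquad \sum_i\operatorname{tr}P_i=\operatorname{tr}(QK)=\sum_jc_jk_j.\tag{12}$$

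Fix $T>0$, and let $p^i_t$ be the density of $X_i+G_{tI}$. Let $W=(W^1,\dots,W^m)$ be a Brownian motion with covariance $K$, so that each $W^i$ is standard. Independently of $W$, let $Y_0=\tilde X+G_{TK}$, where $\tilde X$ is the independent coupling of the $X_i$. Solve
$$dY^i_s=u^i_s\,ds+dW^i_s,\qquad u^i_s=\nabla\log p^i_{T-s}(Y^i_s),\qquad 0\le s<T.$$

Each equation is the time reversal of Brownian motion started from $X_i$ [26]. Its drift is smooth, so pathwise uniqueness holds, and the Yamada–Watanabe theorem gives a strong solution with $Y_s^i\sim p^i_{T-s}$. In particular,
$$\mathbb E\,u_s^i(u^i_s)^T=\mathbf J\big(X_i+G_{(T-s)I}\big).$$
This is integrable in $s$ by (9). Hence $Y_s$ converges in $L^2$ as $s\uparrow T$, and the limit $Y_T$ is a coupling of the $X_i$.

Apply Lemma 3 to each process $C_j^{-1/2}B_jY_s$, and use $h(B_jY_0)\ge h(B_jG_K)+\frac{k_j}2\log T$. Summing over $j$ and using (12), we get
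$$\begin{aligned}\sum_jc_jh(B_jY_T)&\ge\sum_jc_j\Big(h(B_jG_K)+\frac{k_j}2\log T\Big)-\frac12\,\mathbb E\int_0^Tu_s^TQu_s\,ds\\&\ge\sum_jc_jh(B_jG_K)-\frac12\sum_i\operatorname{tr}\Big[P_i\Big(\int_0^T\mathbf J(X_i+G_{tI})\,dt-I\log T\Big)\Big].\end{aligned}$$
By (4), each matrix in round brackets in the last line tends to zero as $T\to\infty$. ∎

The last step needs the full matrix equation (4), because the multipliers $P_i$ depend on the maps $B_j$ and are not multiples of the identity.

## 3 Applications

### 3.1 Deficits and the central limit theorem

The LSI deficit of [5] can be written as
$$\delta_{\mathsf{LSI}}(X)=\tfrac12\big(J(X)-d+\log\det\mathbf N(X)\big).$$
If $\mu_1,\dots,\mu_d$ are the eigenvalues of $\mathbf N(X)$, then
$$2\delta_{\mathsf{LSI}}(X)=\operatorname{tr}\big(\mathbf J(X)-\mathbf N(X)^{-1}\big)+\sum_k\Big(\frac1{\mu_k}-1+\log\mu_k\Big).$$
Both terms are nonnegative. The first vanishes for every Gaussian, and the second measures the distance of $\mathbf N(X)$ from $I$. A small deficit therefore forces $\mathbf N(X)$ to be close to $I$ in Hilbert–Schmidt norm, uniformly in the dimension. The corresponding statement for the covariance is false [22].

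Similarly, let $\mu_k$ now be the eigenvalues of $\mathbf N(X)^{-1}\mathbf N(Y)$, and let $\bar\theta=1-\theta$. Then (5) gives
$$h\big(\sqrt\theta X+\sqrt{\bar\theta}\,Y\big)-\theta h(X)-\bar\theta h(Y)\ge\frac12\sum_k\log\frac{\theta+\bar\theta\mu_k}{\mu_k^{\bar\theta}}.$$

The monotonicity theorem of Artstein, Ball, Barthe and Naor [27] also lifts to matrices.

**Corollary 1.** *Let $X_1,X_2,\dots$ be i.i.d., centered and admissible, and let $S_m=m^{-1/2}\sum_{i\le m}X_i$. Then*
$$\mathbf N(S_1)\preceq\mathbf N(S_2)\preceq\cdots,\qquad \mathbf N(S_m)\to\operatorname{Cov}(X_1).$$

*Proof.* We apply the argument of [27, 28] in each direction. Add an independent copy of $G_K$ to each $X_i$. Let $T$ be the sum of $m+1$ of the resulting vectors, and let $T^{(j)}$ be the same sum with the $j$-th term omitted. Let $\rho$ be the score function of $T^{(j)}$.

The score of $T$ equals $\mathbb E\big[\frac1{m+1}\sum_j\rho(T^{(j)})\,\big|\,T\big]$. The variance-drop lemma states that a sum of centered functions, each omitting a different one of $m+1$ independent variables, has variance at most $m$ times the sum of their variances. Applied to $v^T\rho(T^{(j)})$, it gives
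$$v^T\mathbf J(T)v\le\frac m{m+1}\,v^T\mathbf J(T^{(1)})v.$$
After rescaling, this says $\mathbf J(S_{m+1}+G_K)\preceq\mathbf J(S_m+G_K)$ for every $K\succ0$. Hence $\mathcal F_{S_{m+1}}\succeq\mathcal F_{S_m}$, and (11) gives monotonicity.

The limit is at most $\operatorname{Cov}(X_1)$ by (ii). It has the same determinant, by the entropic central limit theorem [23]. So the two matrices are equal. ∎

### 3.2 The entropy power spectrum

The Kolmogorov–Szegő formula expresses the entropy rate of a Gaussian process through its spectral density. Non-Gaussian processes have a substitute for the spectral density, and it obeys the EPI at each frequency.

**Corollary 2.** *To every real stationary process $X$ with finite variance and finite entropy rate $\bar h(X)$, one can attach a function $n_X\ge0$ on $[-\pi,\pi]$ such that*
$$\bar h(X)=\frac1{4\pi}\int_{-\pi}^{\pi}\log\big(2\pi e\,n_X(\omega)\big)\,d\omega.$$
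*If $X,Y$ are independent processes of this kind and $H$ is a filter with finite support, then*
$$n_{H*X+Y}(\omega)\ge|\hat H(\omega)|^2\,n_X(\omega)+n_Y(\omega)\quad\text{for a.e. }\omega.$$
*For a Gaussian process, $n_X$ is the spectral density. For an i.i.d. process it is the constant $N(X_0)$.*

*Proof.* For finite intervals $\Lambda\subset\Lambda'$, property (iii) gives $\mathbf N(X_{\Lambda'})|_\Lambda\preceq\mathbf N(X_\Lambda)$. So $\mathbf N(X_{\Lambda'})|_\Lambda$ decreases to a limit as $\Lambda'\uparrow\mathbb Z$. These limits are consistent, positive semidefinite and shift invariant. By Herglotz's theorem they are the Toeplitz matrices $T_n$ of a measure $\nu_X$. Let $n_X$ be the density of the absolutely continuous part of $\nu_X$ with respect to $d\omega/2\pi$.

Since $T_n\preceq\mathbf N(X_{[1,n]})$, we have $\log\det(2\pi eT_n)\le2h(X_{[1,n]})$.

For the opposite bound, put $T_{n,r}=\mathbf N(X_{[1-r,n+r]})|_{[1,n]}$. Split the window $[1-r,kn+r]$ into $k$ central blocks of length $n$ and $2r$ single sites. Fischer's determinant inequality, with (i)–(iii), gives
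$$2h(X_{[1-r,kn+r]})\le k\log\det(2\pi eT_{n,r})+2r\log(2\pi e\operatorname{Var}X_0).$$
Divide by $k$, let $k\to\infty$, and then let $r\to\infty$. This gives $2n\bar h(X)\le\log\det(2\pi eT_n)$. The two bounds and Szegő's theorem prove the entropy formula.

Every window of $H*X+Y$ is a surjective linear image of windows of $X$ and $Y$. By (iii) and (iv), its entropy power matrix dominates the corresponding Toeplitz matrix of $|\hat H|^2\nu_X+\nu_Y$. In the limit,
$$\nu_{H*X+Y}\ge|\hat H|^2\nu_X+\nu_Y.$$
Take absolutely continuous parts. The two examples follow from (ii) and (iv). ∎

### 3.3 Converses for vector Gaussian coding problems

Coding theorems need a $d\times d$ matrix for a block of $n$ vectors. View the block as a $d\times n$ matrix $X$, and let $O$ be an independent, uniformly random $n\times n$ signed permutation matrix. By (iii), the matrix $\mathbf N(XO|U,O)$ commutes with all signed permutations of the columns. It therefore has the form $M\otimes I_n$, and we write $M=\mathbf N_n(X|U)$.

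By Theorem 1, this matrix has the following properties:

- $h(X|U)=\frac n2\log\det\big(2\pi e\,\mathbf N_n(X|U)\big)$.
- It is at most the average of the conditional covariances of the columns.
- It decreases under conditioning.
- If $W$ is independent of $(X,U)$ and has i.i.d. $\mathcal N(0,K)$ columns, and $AA^T+K\succ0$, then
$$\mathbf N_n(AX+W|U)\succeq A\,\mathbf N_n(X|U)A^T+K.\tag{13}$$

Scalar converses based on the EPI can now be repeated for vectors. We give two examples.

**The degraded vector broadcast channel.** This capacity region is known [6]. We include it to show that Bergmans' scalar argument [29] now works without enhancement.

Let $Y_k=X+W_k$ have noise covariances $0\prec K_1\preceq\dots\preceq K_r$, and let the average input covariance be at most $S$. Let $U_k$ consist of the messages of users $k+1,\dots,r$. Set $S_0=0$ and $S_k=\mathbf N_n(Y_k|U_k)-K_k$. By monotonicity under conditioning and (13),
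$$S_k+K_k\succeq\mathbf N_n(Y_k|U_{k-1})\succeq S_{k-1}+K_k.$$
Thus $0\preceq S_1\preceq\dots\preceq S_r\preceq S$. Fano's inequality gives
$$R_k\le\frac{h(Y_k|U_k)-h(Y_k|U_{k-1})}n+o(1)\le\frac12\log\frac{\det(S_k+K_k)}{\det(S_{k-1}+K_k)}+o(1).$$
These are the rates of Gaussian superposition coding.

**One helper and many decoders.** A helper observes i.i.d. copies of $Y\sim\mathcal N(0,K_0)$ and sends one message, at rate $R_0$, to all decoders. Encoder $j$ observes $X_j=A_jY+W_j$, where $W_j\sim\mathcal N(0,K_j)$ is independent of $Y$, and sends at rate $R_j$ to decoder $j$. That decoder must reproduce $X_j$ with average error covariance at most $D_j$. All the matrices $K_j$ and $D_j$ are positive definite.

Put $r(P,D)=\frac12\sum_k\log^+\lambda_k(D^{-1}P)$, where the $\lambda_k$ are eigenvalues. This function is nondecreasing in $P$.

**Corollary 3.** *The rate region is the closure of the set of rates that satisfy, for some $0\prec\Theta\preceq K_0$,*
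$$R_0\ge\frac12\log\frac{\det K_0}{\det\Theta},\qquad R_j\ge r\big(A_j\Theta A_j^T+K_j,\ D_j\big)\quad\text{for all }j.$$

The case of one decoder is the theorem of Rahman and Wagner [30].

*Proof.* Achievability is standard. The helper quantizes $Y$ through a Gaussian test channel with error covariance $\Theta$, and each encoder uses Wyner–Ziv coding.

For the converse, let $V$ be the helper's message and $U_j$ the message of encoder $j$. Put $\Theta=\mathbf N_n(Y|V)$. Then $\Theta\preceq K_0$, and $nR_0\ge I(Y;V)$ gives the bound on $R_0$.

Next put $P=\mathbf N_n(X_j|V)$ and $M=\mathbf N_n(X_j|U_j,V)$. Then $M\preceq P$ and $M\preceq D_j$. Diagonalize $P$ and $D_j$ simultaneously and apply Hadamard's inequality to $M$. This gives
$$R_j\ge\frac1nI(X_j;U_j|V)=\frac12\log\frac{\det P}{\det M}\ge r(P,D_j).$$
Finally, $P\succeq A_j\Theta A_j^T+K_j$ by (13). ∎

### 3.4 A refinement of the Brunn–Minkowski inequality

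For a compact set $A\subset\mathbb R^d$ of positive volume, let $\mathbf N(A)$ be the entropy power matrix of its uniform distribution.

**Corollary 4.** *Let $A,B$ be two such sets, and let $\mu_1,\dots,\mu_d$ be the eigenvalues of $\mathbf N(A)^{-1}\mathbf N(B)$. Then*
$$\operatorname{Vol}(A+B)\ge\operatorname{Vol}(A)\prod_{k}\big(1+\sqrt{\mu_k}\big),\qquad\text{where}\quad\prod_k\sqrt{\mu_k}=\frac{\operatorname{Vol}(B)}{\operatorname{Vol}(A)}.$$

*Proof.* Every coupling of the two uniform distributions satisfies $h(X_1+X_2)\le\log\operatorname{Vol}(A+B)$. Choose coordinates in which $\mathbf N(A)=I$ and $\mathbf N(B)=\operatorname{diag}(\mu_k)$. Apply Theorem 3(b) to the sum map, using the Gaussian coupling $Z_2=\operatorname{diag}(\sqrt{\mu_k})Z_1$. The product formula is (i). ∎

By the AM–GM inequality, Corollary 4 implies the Brunn–Minkowski inequality. It is an equality for any two boxes with parallel axes, whether or not they are homothetic.

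## 4 Concluding Remarks

The construction uses the heat flow only through two facts: the estimation error increases with the noise covariance, and its trace integrates to the entropy. Three natural questions are not settled here.

First, we do not know whether $t\mapsto\mathbf N(X+G_{tK})$ is concave in the positive semidefinite order. This would be a matrix form of Costa's concavity theorem. An earlier vector generalization of that theorem is false [31].

Second, Corollary 1 treats identically distributed summands. We have not proved a matrix form of the subset-sum inequalities of [28] for general summands.

Third, our coding arguments cover problems whose scalar converse uses only the conditional EPI. They do not settle the vector Gaussian two-encoder problem, in which both sources carry distortion constraints. That problem appears to need a matrix form of the strengthened EPI used in [5].
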